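\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\RIT}{\textrm{RIT}}
\newcommand{\NCRANK}{\textrm{ncRANK}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\free}{\mathrm{free}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diag}{diag}

\title{A Reduction from Operator Scaling to Matrix Inversion\\ and Related Results}
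\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \emph{operator scaling}. Given $n\times n$ matrices
$A_1,\ldots,A_m$ such that $\sum_i A_ix_i$ has full noncommutative
rank, the task is to find changes of bases that make the tuple doubly
stochastic up to error $\eps$. This is the optimization problem behind
the analytic algorithm for noncommutative rank. Its known algorithms
are iterative, with iteration bounds that grow with the bit length of
the input.

We ask whether the problem has a fast parallel algorithm, and prove the
following.
\begin{enumerate}
\item Operator scaling reduces to inverting a single matrix. Let
  $M=\sum_i A_i\otimes Z_i$, where the $Z_i$ are random, slightly
  rectangular integer matrices of size $\poly(n,m,1/\eps)$. Then the
  partial trace of $(M^*M)^{-1}$ is an $\eps$-scaling. One choice of
  the $Z_i$ serves all complex inputs at once.
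\item Consequently, for inverse polynomial $\eps$, computing an
  $\eps$-scaling and approximating the capacity within a factor
  $1\pm\eps$ are in $\RNC^2$. The algorithm makes $\poly(n,m,1/\eps)$
  arithmetic operations, whatever the numbers in the input.
\item The same bounds hold for scaling Brascamp--Lieb data with
  arbitrary exponents, and in particular for approximate Forster
  transforms.
\end{enumerate}
\end{abstract}

\section{Introduction}

This paper concerns two problems about a tuple $A=(A_1,\ldots,A_m)$ of
$n\times n$ complex matrices. The first is the \emph{noncommutative
rank} problem, $\NCRANK$, which asks for the rank of $\sum_iA_ix_i$ over
the free skew field. Rational identity testing for noncommutative
formulas, $\RIT$, reduces to it \cite{HW15}. The second is
\emph{operator scaling}, which asks for invertible $P,Q$ such that the
matrices $B_i=PA_iQ$ satisfy
\[
 \sum_i B_iB_i^*=I,\qquad \Big\|\sum_i B_i^*B_i-I\Big\|\le\eps .
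\]
Gurvits \cite{Gur04} introduced the second problem as a generalization
of matrix scaling. It is solvable for every $\eps>0$ exactly when the
noncommutative rank is $n$, so a scaling is a quantitative witness of
full rank. Garg et al.\ \cite{GGOW20} obtained their polynomial-time
algorithm for $\NCRANK$ in this way; the algorithm of Ivanyos et al.\
\cite{IQS18} is algebraic. A scaling carries more information than the
rank. It determines the \emph{capacity} of $A$, and it is the tool used
for computing Brascamp--Lieb constants \cite{GGOW18}.

\paragraph{Parallel Algorithms for $\NCRANK$}
Arvind and Joglekar \cite{AJ24} asked whether $\NCRANK$ and $\RIT$ are in
$\NC$, and reduced both questions to bivariate $\NCRANK$. Since then,
Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT26} have placed
bipartite matching in $\NC$, by a method that extends to $\NCRANK$ (see
also \cite{KS26}). Polynomial-size hitting sets for rational formulas
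are also known now \cite{OAI26}. These results parallelize the algebraic
side of the theory. They decide whether scalings exist but do not
produce one.

\paragraph{The Complexity of Operator Scaling}
Let $L$ be the bit length of the input. The alternating algorithm of
\cite{Gur04,GGOW20} takes $\poly(n,L,1/\eps)$ iterations, and the
second-order methods of \cite{AGLOW18,BFGOWW19} take
$\poly(n,L,\log(1/\eps))$. Faster convergence is known under a spectral
gap assumption on the input \cite{KLR19}. The dependence on $L$ has been
removed in two special cases: for matrix scaling by Linial,
Samorodnitsky and Wigderson \cite{LSW00}, and for frame scaling, that is,
Forster transforms \cite{For02}, by Diakonikolas, Tzamos and Kane
\cite{DTK23} and by Dadush and Ramachandran \cite{DR24}. All these
algorithms are sequential. For general operators we know of no earlier
algorithm, randomized or not, that has polylogarithmic depth or whose
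number of arithmetic operations is independent of $L$.

\paragraph{Scaling and Free Probability}
The link between scaling and random matrices that we use is not new.
Barvinok \cite{Bar99} estimated permanents and mixed discriminants by
Gaussian determinants. Mai and Speicher \cite{MS24} expressed the
capacity as the Fuglede--Kadison determinant of a matrix with free
semicircular entries. Hoffmann, Mai and Speicher \cite{HMS23} approached
$\NCRANK$ by iterating the matrix Dyson equation of \cite{HRS07}, and our
equation~\eqref{dyson} is a Dyson equation. To compare Gaussian matrices
with their free limits we rely on Bandeira, Boedihardjo and van Handel
\cite{BBvH23}.

\subsection{This paper: results and proof ideas}

We show that a scaling can be written down by a formula, with no
iteration.

\begin{itemize}
\item[1.] Our main result (Theorem~\ref{thm-main}) is the following.
  There are integers $p>q$, bounded by $\poly(n,m,1/\eps)$, and integer
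  $p\times q$ matrices $Z_1,\ldots,Z_m$, such that for \emph{every} tuple
  $A$ of full noncommutative rank the $n\times n$ matrix
  \[
   Y=\Tr_q\big[(M^*M)^{-1}\big],\qquad M=\sum_i A_i\otimes Z_i,
  \]
  solves the scaling problem, with $Q=Y^{1/2}$ and
  $P=(\sum_iA_iYA_i^*)^{-1/2}$. Here $\Tr_q$ is the partial trace. Random
  $Z_i$ have this property with good probability.

\item[2.] Since matrix inversion is in $\NC^2$, operator scaling and
  capacity approximation are in $\RNC^2$ when $1/\eps$ is polynomial
  (Corollary~\ref{cor-rnc}). The algorithm is also strongly polynomial
  for such $\eps$. Its random bits do not depend on the input, so both
  problems have non-uniform deterministic $\NC^2$ circuits.

\item[3.] We obtain the same bounds for bringing a Brascamp--Lieb datum
  close to geometric position (Theorem~\ref{thm-bl}). The exponents are
  arbitrary, and the bounds do not depend on their denominators.
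\end{itemize}

We do not obtain a uniform deterministic algorithm, because we have no
explicit construction of the $Z_i$. Also, the dependence on $1/\eps$ is
polynomial rather than logarithmic, and the polynomials are large.

The proof runs as follows. The matrix $M^*M$ can be arbitrarily ill
conditioned, so estimates from random matrix theory do not apply to it
directly. We therefore change bases, in the analysis only, using the
solution of a regularized scaling equation with parameter $c=q/p$. In
the new bases $(M^*M)^{-1}$ is a corner of the inverse of a Hermitian
matrix with bounded coefficients. The free limit of this matrix is
invertible if a certain linear map is a strict contraction.

The key step is that this map \emph{always} has an inverse polynomial
spectral gap (Lemma~\ref{lem-gap}). A small gap would produce subspaces
of dimensions $u$ and $v$ with $v$ very close to $cu$. Dimensions are
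integers, and we choose $c$ to keep away from all such fractions $v/u$.
This is why the size of the input numbers never enters.

\section{Preliminaries}

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the
Frobenius norm and $\preceq$ for the semidefinite order. The partial
trace $\Tr_q:\C^{n\times n}\otimes\C^{q\times q}\to\C^{n\times n}$ is
given by $\Tr_q(P\otimes Q)=\tr(Q)P$. The matrix $\frac1q\Tr_qW$ is an
average of $q$ principal submatrices of $W$, so its norm is at most
$\|W\|$.

\paragraph{Matrix Tuples}
It is convenient to allow rectangular tuples $A=(A_1,\ldots,A_m)$ with
$A_i\in\C^{r\times n}$. Put
\[
 T_A(Y)=\sum_iA_iYA_i^*,\qquad T_A^*(X)=\sum_iA_i^*XA_i .
\]
Both maps preserve $\preceq$, and $\tr(XT_A(Y))=\tr(T_A^*(X)Y)$.

\begin{definition}
For a positive integer $K$, the tuple $A$ is \emph{$K$-expanding} if
$\dim\sum_iA_iU\ge K\dim U$ for every subspace $U\subseteq\C^n$. A square
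tuple is \emph{full} if it is $1$-expanding.
\end{definition}

A square tuple is full if and only if its noncommutative rank is $n$
\cite{FR04}.

\paragraph{The Algorithmic Problems}
Suppose $T_A(I)$ is invertible, as it is for a full tuple. For $Y\succ0$
let
\[
 S_A(Y)=Y^{1/2}\,T_A^*\big(T_A(Y)^{-1}\big)\,Y^{1/2}.
\]
This matrix has trace $r$ and is unchanged when $Y$ is multiplied by a
positive scalar. The matrices $B_i=T_A(Y)^{-1/2}A_iY^{1/2}$ satisfy
$\sum_iB_iB_i^*=I$ and $\sum_iB_i^*B_i=S_A(Y)$. For a full tuple $A$ we
consider two problems.
\begin{enumerate}
\item \emph{Operator scaling}: find an \emph{$\eps$-scaling}, that is, a
  matrix $Y\succ0$ with $\|S_A(Y)-I\|\le\eps$.
\item \emph{Capacity}: approximate
  $\capa(A)=\inf_{Y\succ0}\det T_A(Y)/\det Y$ within a factor $1\pm\eps$.
\end{enumerate}
A one-sided bound on $S_A(Y)$ is enough for both.

\begin{lemma}\label{lem-cap}
Let $A$ be full, $Y\succ0$, and $S_A(Y)\succeq(1-\eta)I$ with
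$0\le\eta<1/n$. Then $\|S_A(Y)-I\|\le n\eta$ and
\[
 (1-n\eta)^n\,\frac{\det T_A(Y)}{\det Y}\le\capa(A)\le\frac{\det T_A(Y)}{\det Y}.
\]
\end{lemma}

This is essentially known \cite{LSW00,Gur04,GGOW20}. We include a proof
in the appendix.

\paragraph{The Classes $\NC^2$ and $\RNC^2$}
These are the problems solved by uniform circuits of polynomial size and
depth $O(\log^2)$, respectively without and with random bits. The
characteristic polynomial and the adjugate of a matrix have
division-free arithmetic circuits of polynomial size, polynomial degree
and depth $O(\log^2)$ \cite{Ber84}. For rational matrices they are
computable in $\NC^2$ \cite{BCP83}.

\paragraph{Gaussian Matrices and Their Free Limits}
Let $H_0,H_1,\ldots,H_N$ be Hermitian $d\times d$ matrices and let
$g_1,\ldots,g_N$ be independent standard real Gaussians. The full Fock
space is the Hilbert space with an orthonormal basis indexed by the words
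over $\{1,\ldots,N\}$. Let $\Omega$ be the empty word and let $\ell_k$ be
the operator that prepends the letter $k$. Thus
$\ell_j^*\ell_k=\delta_{jk}$ and $\ell_k^*\Omega=0$. The operators
$\ell_k+\ell_k^*$ form a free semicircular family. Define
\[
 X=H_0+\sum_{k\ge1}g_kH_k,\qquad
 X_\free=H_0\otimes1+\sum_{k\ge1}H_k\otimes(\ell_k+\ell_k^*).
\]
For an operator $W$ on $\C^d\otimes(\text{Fock space})$, let
$\langle W\rangle\in\C^{d\times d}$ be its compression to
$\C^d\otimes\Omega$. Put
\[
 \sigma^2=\Big\|\sum_{k\ge1}H_k^2\Big\|,\qquad
 \nu^2=\max_{\|W\|_F\le1}\ \sum_{k\ge1}|\tr(H_kW)|^2 .
\]
So $\nu^2$ is the norm of the covariance matrix of the entries of $X$. By
duality, the map $g\mapsto X$ is $\nu$-Lipschitz for the Frobenius norm.

\begin{theorem}[{\cite[Section 2]{BBvH23}}]\label{thm-bbvh}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item[(a)] For $s\ge0$, with probability at least $1-e^{-s^2}$, every
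  eigenvalue of $X$ is within distance
  $C\big(\sqrt{\nu\sigma}\,(\log d)^{3/4}+\nu s\big)$ of the spectrum of
  $X_\free$.
\item[(b)] For real $z>0$,
  $\big\|\E(X-\mathrm{i}z)^{-1}-\langle(X_\free-\mathrm{i}z)^{-1}\rangle\big\|
  \le C\nu^2\sigma^2/z^5$.
\end{enumerate}
\end{theorem}

In \cite{BBvH23} the term $\nu s$ of (a) appears with a parameter
$\sigma_*\le\nu$ in place of $\nu$. We also need three classical facts;
see \cite{DS01} for the first two and \cite{Ess58} for the third.

\begin{fact}\label{fact-gauss}\hfill
\begin{enumerate}
\item[(a)] A real $\lambda$-Lipschitz function of independent standard
  Gaussians deviates from its mean by more than $s$ with probability at
  most $2e^{-s^2/2\lambda^2}$.
\item[(b)] A $p\times q$ matrix of independent Gaussians of mean $0$ and
  variance $1/p$ has norm more than $2+\sqrt{q/p}$ with probability at
  most $e^{-p/2}$.
\item[(c)] A sum $\xi$ of $t$ independent random signs can be coupled with
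  a standard Gaussian $g$ so that $\E|\xi/\sqrt t-g|=O(1/\sqrt t)$.
\end{enumerate}
\end{fact}

\section{The Regularized Scaling Equation}\label{sec-reg}

In this section and the next, $n,r,m,K,h$ are positive integers with
$r\ge Kn$ and $h\ge2n$, all tuples consist of $m$ matrices of size
$r\times n$, and
\[
 c=K-\frac1h .
\]
Note that $c\ge1/2$, $cn\le r$ and $n\le r$. For operator scaling the
reader may take $K=1$ and $r=n$.

An exact scaling need not exist, even for a full tuple. We work instead
with the equation
\begin{equation}\label{dyson}
 Y^{-1}=T_A^*\big((I+cT_A(Y))^{-1}\big),\qquad Y\succ0 .
\end{equation}

\begin{lemma}\label{lem-exist}
If $A$ is $K$-expanding then \eqref{dyson} has a solution.
\end{lemma}

The proof is a compactness argument and is given in the appendix. Any
matrix close to a solution gives the one-sided bound that we need.

\begin{lemma}\label{lem-near}
Let $T_A(I)$ be invertible, let $Y_*$ solve \eqref{dyson}, and suppose
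$(1-\alpha)Y_*\preceq Y\preceq(1+\alpha)Y_*$ with $0<\alpha<1$. Then
$S_A(Y)\succeq c(1-2\alpha)I$.
\end{lemma}

\begin{proof}
We have $cT_A(Y)\preceq(1+\alpha)(I+cT_A(Y_*))$. Invert this inequality
and apply $T_A^*$. By \eqref{dyson},
\[
 T_A^*\big(T_A(Y)^{-1}\big)\succeq\frac{c}{1+\alpha}\,Y_*^{-1}
 \succeq\frac{c(1-\alpha)}{1+\alpha}\,Y^{-1}\succeq c(1-2\alpha)Y^{-1}.
 \qedhere
\]
\end{proof}

A solution of \eqref{dyson} brings $A$ into a compact set, which we now
define.

\begin{definition}
A tuple $B$ is \emph{normalized} if $T_B^*(I)=I$ and the matrix
$D_B=I-cT_B(I)$ is positive semidefinite. We write $\cN$ for the set of
normalized tuples.
\end{definition}

For $B\in\cN$ we have $\|B_i\|\le1$ and $\sum_i\|B_i\|_F^2=n$. If $Y_*$
solves \eqref{dyson}, put
\begin{equation}\label{gauge}
 X_*=(I+cT_A(Y_*))^{-1},\qquad B_i=X_*^{1/2}A_iY_*^{1/2}.
\end{equation}
Then $T_B^*(I)=Y_*^{1/2}T_A^*(X_*)Y_*^{1/2}=I$ and
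$X_*+cT_B(I)=X_*^{1/2}(I+cT_A(Y_*))X_*^{1/2}=I$. Hence $B\in\cN$ and
$D_B=X_*$.

\subsection{A spectral gap for all normalized tuples}

Consider the real vector space of pairs $f=(V,W)$ of Hermitian matrices of
sizes $r$ and $n$, with the inner product
$\langle(V,W),(V',W')\rangle=\tr(VV')+c\tr(WW')$ and the associated norm
$|f|$. For $B\in\cN$ define
\[
 \cS(V,W)=\big(cT_B(W),\,T_B^*(V)\big).
\]
This map is self-adjoint, because
$\langle\cS(V,W),(V',W')\rangle=c\tr(V'T_B(W))+c\tr(VT_B(W'))$.

\begin{lemma}\label{lem-gap}
Let $\gamma=1/(4r^2h)$. For every $B\in\cN$ and every pair $f$ we have
$|\cS f|\le(1-\gamma)|f|$.
\end{lemma}

\begin{proof}
Replacing $(V,W)$ by $(V,-W)$ changes the sign of
$\langle f,\cS f\rangle$ and preserves $|f|$. As $\cS$ is self-adjoint,
it is therefore enough to show that
$\mathcal{E}:=|f|^2-\langle f,\cS f\rangle\ge\gamma|f|^2$ for all $f$.

Let $x_1,\ldots,x_r$ and $y_1,\ldots,y_n$ be orthonormal eigenbases of $V$
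and $W$, with eigenvalues $v_a$ and $w_b$. Define nonnegative weights
\[
 \omega_{ab}=c\sum_i|x_a^*B_iy_b|^2,\qquad \delta_a=x_a^*D_Bx_a .
\]
Since $B$ is normalized, $\sum_a\omega_{ab}=c$ and
$\delta_a+\sum_b\omega_{ab}=1$. Consequently
\[
 \mathcal{E}=\sum_av_a^2+c\sum_bw_b^2-2\sum_{a,b}\omega_{ab}v_aw_b
 =\sum_{a,b}\omega_{ab}(v_a-w_b)^2+\sum_a\delta_av_a^2 .
\]
This is the energy of a function on a weighted graph. The graph has $r$
row vertices with values $v_a$, $n$ column vertices with values $w_b$,
and a ground vertex with value $0$. Row $a$ is joined to column $b$ with
weight $\omega_{ab}$, and to the ground with weight $\delta_a$.

Every cut of this graph has weight at least $1/h$. Indeed, let $R$ be a
nonempty set consisting of $v$ rows and $u$ columns. The total weight at
its rows is $v$, and at its columns it is $cu$. The edges inside $R$ have
weight at most $\min(v,cu)$, so the edges leaving $R$ have weight at
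least
\[
 v+cu-2\min(v,cu)=|v-cu|=\Big|(v-Ku)+\frac uh\Big| .
\]
If $u=0$ this is at least $1$. Otherwise $1/h\le u/h\le1/2$, and since
$v-Ku$ is an integer it is at least $1/h$.

Replace all values by their absolute values, which does not increase the
energy. Sort them as
$\varphi_1\ge\cdots\ge\varphi_{r+n}\ge\varphi_{r+n+1}=0$, with the ground
last. For $j<k$ we have
$(\varphi_j-\varphi_k)^2\ge\sum_{l=j}^{k-1}(\varphi_l-\varphi_{l+1})^2$.
Summing over the edges, and using the cut after each position $l$, we get
\[
 \mathcal{E}\ge\frac1h\sum_{l=1}^{r+n}(\varphi_l-\varphi_{l+1})^2
 \ge\frac{\varphi_1^2}{h(r+n)}\ge\frac{\varphi_1^2}{2rh}.
\]
Finally, $|f|^2\le(r+cn)\varphi_1^2\le2r\varphi_1^2$.
\end{proof}

\begin{remark}
Passing from an operator to a nonnegative matrix by choosing eigenbases
is a standard device in operator scaling \cite{Gur04,GGOW20}, and the
last step is the usual level-set argument. What is specific here is the
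choice of $c$. It makes every cut heavy, so no connectivity assumption on
$B$ is needed.
\end{remark}

\section{Reduction from the Regularized Equation to Matrix Inversion}

Let $p$ be a multiple of $h$, let $q=cp$, and let $d=rp+nq\le2rp$. For
$B\in\cN$ and a tuple $G$ of $m$ real $p\times q$ matrices, define the
Hermitian $d\times d$ matrices
\[
 \cL(B,G)=\begin{pmatrix}D_B\otimes I_p&\sum_iB_i\otimes G_i\\[2pt]
 \sum_iB_i^*\otimes G_i^T&0\end{pmatrix},\qquad
 J=\begin{pmatrix}I_{rp}&0\\0&-I_{nq}\end{pmatrix}.
\]
For a $d\times d$ matrix $W$ with lower right block $W_{22}$, put
$\Gamma(W)=-\frac1q\Tr_qW_{22}$. Then $\|\Gamma(W)\|\le\|W\|$ and
$\Gamma(J)=I$.

\begin{lemma}\label{lem-schur}
Let $Y_*$ solve \eqref{dyson} for $A$, let $B$ be given by \eqref{gauge},
and let $M=\sum_iA_i\otimes G_i$. If $\cL(B,G)$ is invertible then so is
$M^*M$, and
\[
 \Gamma\big(\cL(B,G)^{-1}\big)
 =Y_*^{-1/2}\Big(\frac1q\Tr_q\big[(M^*M)^{-1}\big]\Big)Y_*^{-1/2}.
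\]
\end{lemma}

\begin{proof}
The upper left block of $\cL(B,G)$ is $X_*\otimes I$, which is invertible.
The upper right block is $(X_*^{1/2}\otimes I)M(Y_*^{1/2}\otimes I)$. So
the Schur complement is
$-(Y_*^{1/2}\otimes I)M^*M(Y_*^{1/2}\otimes I)$. It is invertible, and its
inverse is the lower right block of $\cL(B,G)^{-1}$.
\end{proof}

Our goal is thus to show that $\Gamma(\cL(B,G)^{-1})$ is close to $I$. We
do this first in the free limit, then for Gaussian $G$ and a fixed $B$,
and finally for all $B$ together.

\subsection{The free limit}

Let the entries of the $G_i$ be independent Gaussians of mean $0$ and
variance $1/p$. Then $\cL(B,G)$ has the form $H_0+\sum_kg_kH_k$ of
Theorem~\ref{thm-bbvh}, where $k$ ranges over the triples $(i,a,b)$,
$E_{ab}$ denotes a $p\times q$ matrix unit, and
\[
 H_0=\begin{pmatrix}D_B\otimes I&0\\0&0\end{pmatrix},\qquad
 H_{(i,a,b)}=\frac1{\sqrt p}\begin{pmatrix}0&B_i\otimes E_{ab}\\
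 B_i^*\otimes E_{ab}^T&0\end{pmatrix}.
\]
Let $\cL_\free$ be the corresponding free operator. Identify a pair
$f=(V,W)$ with the matrix $\diag(V\otimes I_p,\,W\otimes I_q)$. Since
$\sum_{a,b}E_{ab}E_{ab}^T=qI_p$ and $\sum_{a,b}E_{ab}^TE_{ab}=pI_q$, we
have
\begin{equation}\label{cov}
 \sum_kH_k\,f\,H_k=\cS f .
\end{equation}

\begin{lemma}\label{lem-free}
Let $\kappa=128\,r^5h^2$. For every $B\in\cN$ the operator $\cL_\free$ is
invertible, $\|\cL_\free^{-1}\|\le\kappa$, and
$\langle\cL_\free^{-1}\rangle=J$.
\end{lemma}

\begin{proof}
We use a factorization on Fock space, of the kind used by Lehner
\cite{Leh99}. Write $f$ for $f\otimes1$, and let
$R=\sum_kH_k\otimes\ell_k$. By \eqref{cov}, $R^*fR=\cS f$ for every pair
$f$. The matrix $J$ is the pair $(I,-I)$, and
\[
 J+\cS J=\big(I-cT_B(I),\,-I+T_B^*(I)\big)=(D_B,0)=H_0 .
\]
As $J^2=I$, it follows that
\begin{equation}\label{factor}
 (1+JR)^*\,J\,(1+JR)=J+R+R^*+\cS J=\cL_\free .
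\end{equation}

Every pair commutes with $J$, so $(JR)^*f(JR)=\cS f$. By induction,
$\|(JR)^j\|^2=\|\cS^j(I,I)\|$. Now $|(I,I)|\le\sqrt{2r}$, and
$\|f\|\le\sqrt2\,|f|$ because $c\ge1/2$. Lemma~\ref{lem-gap} therefore
gives
\[
 \|(JR)^j\|^2\le2\sqrt r\,(1-\gamma)^j .
\]
So the Neumann series for $(1+JR)^{-1}$ converges. Using
$1-\sqrt{1-\gamma}\ge\gamma/2$, we find
$\|(1+JR)^{-1}\|^2\le8\sqrt r/\gamma^2\le\kappa$. By \eqref{factor},
\[
 \cL_\free^{-1}=(1+JR)^{-1}\,J\,\big((1+JR)^*\big)^{-1},
\]
and the norm bound follows. Finally, $(1+JR)^*=1+R^*J$ is the identity on
$\C^d\otimes\Omega$, and hence so is its inverse. This gives
$\langle\cL_\free^{-1}\rangle=J$.
\end{proof}

\subsection{Gaussian matrices}

\begin{lemma}\label{lem-gauss}
There is an absolute constant $e_0$ with the following property. Let
$0<\alpha<1$, $\Lambda=\kappa/\alpha$ and $p\ge\Lambda^{2e_0}$. For each
fixed $B\in\cN$, with probability at least $1-\exp(-p/\Lambda^{e_0})$, the
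matrix $\cL=\cL(B,G)$ is invertible and satisfies
\[
 \|\cL^{-1}\|\le2\kappa,\qquad \|\Gamma(\cL^{-1})-I\|\le\alpha/2 .
\]
\end{lemma}

\begin{proof}
We first bound the parameters of Theorem~\ref{thm-bbvh}. By \eqref{cov},
$\sigma^2=\|\cS(I,I)\|\le1$. For a $d\times d$ matrix $W$, the number
$\tr(H_{(i,a,b)}W)$ involves only two submatrices $W'_{ab},W''_{ab}$ of
$W$, one in each off-diagonal block. These submatrices are disjoint for
different $(a,b)$. By Cauchy--Schwarz,
\[
 |\tr(H_{(i,a,b)}W)|^2\le\frac2p\,\|B_i\|_F^2
 \big(\|W'_{ab}\|_F^2+\|W''_{ab}\|_F^2\big).
\]
Summing over $i,a,b$ gives $\nu^2\le2n/p$.

Put $z=\alpha/(40\kappa^2)$. Each of $r,n,\kappa,1/\alpha$ is at most
$\Lambda$, and $\Lambda\ge128$. So for a large enough constant $e_0$, the
assumption on $p$ implies
\[
 C\sqrt\nu\,(\log d)^{3/4}\le\frac1{4\kappa},\qquad
 \frac{C\nu^2}{z^5}\le\frac\alpha8 .
\]

By Lemma~\ref{lem-free}, the spectrum of $\cL_\free$ is at distance at
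least $1/\kappa$ from $0$. Apply Theorem~\ref{thm-bbvh}(a) with
$s=1/(4C\kappa\nu)$. We get $\|\cL^{-1}\|\le2\kappa$, except with
probability $\exp(-p/(32C^2\kappa^2n))$.

Let $F=(\cL-\mathrm{i}z)^{-1}$. By the resolvent identity, $F$ is a
$(\nu/z^2)$-Lipschitz function of the standard Gaussians $g_k$, and so is
every entry of $\Gamma(F)$. Apply Fact~\ref{fact-gauss}(a) to real and
imaginary parts. Except with probability
$4n^2\exp(-\alpha^2z^4p/(128n^3))$, every entry of $\Gamma(F)$ is within
$\alpha/(4n)$ of its mean, and then
$\|\Gamma(F)-\Gamma(\E F)\|\le\alpha/4$.

For an invertible self-adjoint operator $W$ we have
$\|(W-\mathrm{i}z)^{-1}-W^{-1}\|\le z\|W^{-1}\|^2$. Hence, outside the two
exceptional events, $\|\cL^{-1}-F\|\le4z\kappa^2$. Likewise,
Theorem~\ref{thm-bbvh}(b) and Lemma~\ref{lem-free} give
$\|\E F-J\|\le\alpha/8+z\kappa^2$. Altogether,
\[
 \|\Gamma(\cL^{-1})-I\|\le4z\kappa^2+\frac\alpha4+\frac\alpha8+z\kappa^2
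 =\frac\alpha2 .
\]
For $e_0$ large, the two exceptional probabilities add up to at most
$5n^2\exp(-p/\Lambda^{e_0-1})\le\exp(-p/\Lambda^{e_0})$.
\end{proof}

\subsection{One integer tuple for all inputs}

Call a random matrix a \emph{$t$-sign matrix} if its entries are
independent and each is a sum of $t$ independent random signs. The next
theorem is the main technical result of the paper.

\begin{theorem}\label{thm-core}
Let $0<\alpha<1$. There are positive integers $p$, $q=cp$ and $t$,
computable from $n,r,m,K,h,\alpha$ and bounded by
$\poly(r,m,h,1/\alpha)$, with the following property. Let
$Z_1,\ldots,Z_m$ be independent $t$-sign matrices of size $p\times q$.
With probability at least $2/3$, for every tuple $A$ and every solution
$Y_*$ of \eqref{dyson}, the matrix $M=\sum_iA_i\otimes Z_i$ has full column
rank and
\[
 (1-\alpha)Y_*\preceq\frac{pt}{q}\,\Tr_q\big[(M^*M)^{-1}\big]
 \preceq(1+\alpha)Y_* .
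\]
\end{theorem}

\begin{proof}
Let $\rho=\alpha/(100\kappa^2rm)$. The set $\cN$ lies in the unit ball of
the norm $\max_i\|B_i\|$, on a real vector space of dimension $2mrn$. So
it has a $\rho$-net $\cN_0\subseteq\cN$ with at most $(3/\rho)^{2mrn}$
elements.

Choose a polynomially bounded multiple $p\ge\Lambda^{2e_0}$ of $h$ such
that $|\cN_0|\exp(-p/\Lambda^{e_0})$ and $me^{-p/2}$ are both at most
$1/10$. Put $Z_i'=Z_i/\sqrt{pt}$. By Fact~\ref{fact-gauss}(c) we can couple
$Z$ with a Gaussian tuple $G$ as above so that
$\E\sum_i\|Z_i'-G_i\|=O(mpq/\sqrt t)$. Choose a polynomially bounded $t$
that makes this expectation at most $\rho/10$. Then each of the following
events has probability at least $9/10$:
\begin{enumerate}
\item[(i)] the conclusion of Lemma~\ref{lem-gauss} holds for all
  $B^0\in\cN_0$;
\item[(ii)] $\|G_i\|\le2+\sqrt c\le3r$ for all $i$, by
  Fact~\ref{fact-gauss}(b);
\item[(iii)] $\sum_i\|Z_i'-G_i\|\le\rho$, by Markov's inequality.
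\end{enumerate}
Assume that all three occur, which has probability at least $7/10$.

Given $B\in\cN$, pick $B^0\in\cN_0$ within distance $\rho$ of $B$. Write
$\cL=\cL(B,Z')$ and $\cL_0=\cL(B^0,G)$. Their upper left blocks differ in
norm by at most $2cm\rho\le2rm\rho$. Their off-diagonal blocks differ by
at most $\rho+3rm\rho$. So
$\|\cL-\cL_0\|\le6rm\rho=0.06\,\alpha/\kappa^2$. Since
$\|\cL_0^{-1}\|\le2\kappa$, the matrix $\cL$ is invertible,
$\|\cL^{-1}\|\le4\kappa$, and
\[
 \|\cL^{-1}-\cL_0^{-1}\|\le8\kappa^2\|\cL-\cL_0\|\le\alpha/2 .
\]
Therefore $\|\Gamma(\cL^{-1})-I\|\le\alpha$ for every $B\in\cN$. Now take
$B$ from \eqref{gauge} and apply Lemma~\ref{lem-schur} to the tuple $Z'$.
\end{proof}

\section{$\RNC$ Algorithms for Scaling Problems}

\subsection{Operator scaling and capacity}

Combining Lemmas~\ref{lem-cap}, \ref{lem-exist} and~\ref{lem-near} with
Theorem~\ref{thm-core} gives our main result.

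\begin{theorem}\label{thm-main}
For all $n,m$ and $0<\eps<1$ there are integers $p>q$ and $t$, bounded by
$\poly(n,m,1/\eps)$, with the following property. Let $Z_1,\ldots,Z_m$ be
independent $t$-sign matrices of size $p\times q$. With probability at
least $2/3$, the following hold for all
$A_1,\ldots,A_m\in\C^{n\times n}$, where $M=\sum_iA_i\otimes Z_i$.
\begin{enumerate}
\item $A$ is full if and only if $M^*M$ is invertible.
\item If $A$ is full, then $Y=\Tr_q[(M^*M)^{-1}]$ is an $\eps$-scaling of
  $A$, and
  \[
  (1-\eps)\,\frac{\det T_A(Y)}{\det Y}\le\capa(A)\le\frac{\det T_A(Y)}{\det Y}.
  \]
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm-core} with $r=n$, $K=1$,
$h=3n^2\lceil1/\eps\rceil$ and $\alpha=1/h$.

If $A$ is not full, there is a subspace $U$ of some dimension $u\le n$
with $\dim\sum_iA_iU\le u-1$. Then $M$ maps $U\otimes\C^q$ into a space of
dimension at most $(u-1)p$. This is less than $uq=(u-u/h)p$. So $M^*M$ is
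singular, for every choice of $Z$.

If $A$ is full, then \eqref{dyson} has a solution $Y_*$ by
Lemma~\ref{lem-exist}. By Theorem~\ref{thm-core}, $M^*M$ is invertible and
a positive multiple of $Y$ lies between $(1-\alpha)Y_*$ and
$(1+\alpha)Y_*$. Lemma~\ref{lem-near} gives
\[
 S_A(Y)\succeq(1-1/h)(1-2/h)I\succeq(1-\eps/n^2)I .
\]
Apply Lemma~\ref{lem-cap} with $\eta=\eps/n^2$, noting that
$(1-\eps/n)^n\ge1-\eps$.
\end{proof}

\begin{corollary}\label{cor-rnc}
For full tuples with entries in $\mathbb{Q}(\mathrm{i})$, and with
$\lceil1/\eps\rceil$ given in unary, operator scaling and capacity are in
$\RNC^2$ and in non-uniform $\NC^2$. The algorithm makes
$\poly(n,m,1/\eps)$ arithmetic operations and comparisons, on numbers of
polynomial bit length. It may report failure, but it never outputs an
incorrect scaling or estimate.
\end{corollary}

\begin{proof}
Sample $Z$, compute $Y$ and $\det T_A(Y)/\det Y$ exactly, and test whether
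$T_A^*(T_A(Y)^{-1})-(1-\eps/n^2)Y^{-1}$ is positive semidefinite. (We may
assume that $1/\eps$ is an integer.) The test can be read off from the
signs of the coefficients of the characteristic polynomial. If it
succeeds, the output is correct by Lemma~\ref{lem-cap}. By the proof of
Theorem~\ref{thm-main}, $M^*M$ is invertible and the test succeeds with
probability at least $2/3$.

The computation has a constant number of stages, each consisting of
matrix products, adjugates and characteristic polynomials. So the stated
bounds follow from \cite{Ber84,BCP83}. Fixing a good $Z$ for each triple
$n,m,\eps$ gives the non-uniform circuits.
\end{proof}

\begin{remark}
The output $Y$ is rational. Any factorizations $Y=QQ^*$ and
$T_A(Y)^{-1}=P^*P$ give scaling matrices $P,Q$ as in the introduction. The
Cholesky factors can be computed in parallel from minors, up to the square
roots of $2n$ positive rationals.
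\end{remark}

\subsection{Brascamp--Lieb data and Forster transforms}

A \emph{Brascamp--Lieb datum} consists of surjective linear maps
$F_j:\C^n\to\C^{r_j}$ and exponents $w_j>0$, for $1\le j\le N$. Call it
\emph{feasible} if
\[
 \sum_jw_jr_j=n\quad\text{and}\quad
 \dim U\le\sum_jw_j\dim F_jU\ \text{ for every subspace }U\subseteq\C^n .
\]
These are the conditions for finiteness of the Brascamp--Lieb constant
\cite{BCCT08}. For $Y\succ0$, the matrix
\[
 \Pi_j(Y)=Y^{1/2}F_j^*(F_jYF_j^*)^{-1}F_jY^{1/2}
\]
is an orthogonal projection of rank $r_j$. The scaling problem is to find
$Y$ with $\|\sum_jw_j\Pi_j(Y)-I\|\le\eps$, which brings the datum close to
geometric position. When all $r_j=1$, this is an approximate Forster
transform with marginals $w_j$.

\begin{theorem}\label{thm-bl}
For a feasible datum with rational entries and exponents, and with
$\lceil1/\eps\rceil$ given in unary, such a matrix $Y$ can be computed in
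$\RNC^2$, with $\poly(n,N,1/\eps)$ arithmetic operations and comparisons.
\end{theorem}

\begin{proof}
We repeat each map in proportion to its exponent, as in \cite{GGOW18}. Let
$K=\lceil4nN/\eps\rceil$ and $k_j=\lceil Kw_j\rceil$. As $w_j\le n$, the
$k_j$ can be found by polynomially many parallel comparisons. Let $\C^r$
be the direct sum of $k_j$ copies of $\C^{r_j}$ for each $j$, so that
$Kn\le r\le Kn+Nn$. Let $A$ contain one matrix for each summand, namely
$F_j$ followed by the inclusion of that summand. Then
\[
 \dim\sum_iA_iU=\sum_jk_j\dim F_jU\ge K\dim U,
\]
so $A$ is $K$-expanding. The matrix $T_A(Y)$ is block diagonal with
invertible blocks $F_jYF_j^*$. Hence $S_A(Y)=\sum_jk_j\Pi_j(Y)$.

Apply Theorem~\ref{thm-core} with $h=2n$ and $\alpha=\eps/(4n)$, and let
$Y=\Tr_q[(M^*M)^{-1}]$. By Lemmas~\ref{lem-exist} and~\ref{lem-near},
$S_A(Y)\succeq(K-1)(1-2\alpha)I$. Since $0\le k_j-Kw_j<1$,
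\[
 \sum_jw_j\Pi_j(Y)\succeq\frac{S_A(Y)-NI}{K}
 \succeq\Big(1-\frac{N+1}{K}-2\alpha\Big)I\succeq\Big(1-\frac\eps n\Big)I .
\]
The left side has trace $n$, so its eigenvalues lie in
$[1-\eps,1+\eps]$. The complexity bounds follow as in
Corollary~\ref{cor-rnc}.
\end{proof}

\paragraph{Concluding Remarks.}
The algebraic approach to $\NCRANK$ tests whether a blow-up
$\sum_iA_i\otimes Z_i$ has full rank. We have shown that a slightly
rectangular blow-up also contains the answer to the analytic problem, and
this places operator scaling in $\RNC^2$.

The main question left open is to construct in $\NC$ a tuple $Z$ with the
property in Theorem~\ref{thm-core}. That would make all our algorithms
deterministic. A hitting set is not enough for this, since it only
guarantees full rank, whereas our proof needs inverse polynomial bounds on
singular values.

A second question concerns exponentially small $\eps$. Sequentially, our
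scaling can serve as a starting point for the second-order method of
\cite{BFGOWW19}, whose iteration bound depends on the input numbers only
through the initial gap in the objective. We do not know whether such
precision can be reached in polylogarithmic depth.

\newpage
\appendix
\begin{center}\LARGE Appendix\end{center}

\section{Deferred Proofs}

\paragraph{Proof of Lemma~\ref{lem-cap}}

\begin{proof}
The matrix $S_A(Y)$ has trace $n$ and all its eigenvalues are at least
$1-\eta$. So they are at most $1+(n-1)\eta$, which proves the first claim.
The upper bound on the capacity holds by definition.

For the lower bound, let $B_i=T_A(Y)^{-1/2}A_iY^{1/2}$. Then $T_B(I)=I$
and $T_B^*(I)\succeq(1-\eta)I$. For $Y'=Y^{1/2}WY^{1/2}$ we have
\[
 \frac{\det T_A(Y')}{\det Y'}
 =\frac{\det T_A(Y)}{\det Y}\cdot\frac{\det T_B(W)}{\det W}.
\]
So it suffices to prove $\det T_B(W)\ge\lambda^n\det W$ for all $W\succ0$,
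where $\lambda=1-n\eta$.

Let $y_b$ be an orthonormal eigenbasis of $W$, with eigenvalues $w_b$, and
let $x_a$ be an orthonormal eigenbasis of $T_B(W)$. Put
$\omega_{ab}=\sum_i|x_a^*B_iy_b|^2$. The eigenvalues of $T_B(W)$ are the
numbers $\sum_b\omega_{ab}w_b$. The matrix $\omega$ has row sums $1$ and
column sums at least $1-\eta$.

Consider the network with an arc of capacity $\lambda$ from the source to
each row, an arc of capacity $\omega_{ab}$ from row $a$ to column $b$, and
an arc of capacity $\lambda$ from each column to the sink. Take a cut with
row set $R$ on the source side and column set $R'$ on the sink side, and
let $k=|R|+|R'|-n$. Its capacity is $\lambda(n-k)+\omega(R\times R')$. If
$k\le0$ this is at least $\lambda n$. If $k\ge1$ the same holds, because
\[
 \omega(R\times R')\ge(1-\eta)|R'|-(n-|R|)\ge k-n\eta\ge\lambda k .
\]
By the max-flow min-cut theorem, $\omega\ge\lambda\omega'$ entrywise for
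some doubly stochastic matrix $\omega'$. The weighted inequality of
arithmetic and geometric means now gives
\[
 \det T_B(W)=\prod_a\sum_b\omega_{ab}w_b
 \ge\lambda^n\prod_{a,b}w_b^{\,\omega'_{ab}}=\lambda^n\det W .\qedhere
\]
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-exist}}

\begin{proof}
For $Y\succ0$ let $\Phi(Y)=\log\det(I+cT_A(Y))-c\log\det Y$. Its gradient
is
\[
 c\,T_A^*\big((I+cT_A(Y))^{-1}\big)-c\,Y^{-1},
\]
so it is enough to show that $\Phi$ attains a minimum.

Let $e_1,\ldots,e_n$ be an orthonormal basis of $\C^n$. A \emph{selection}
picks, for each $b=1,\ldots,n$, a group of $K$ vectors of the form
$A_ie_{b'}$ with $b'\le b$. Since $A$ is $K$-expanding, we can greedily find
a selection whose $Kn$ vectors are linearly independent. Define the
\emph{value} of a selection to be the minimum, over $0\le k\le n$, of the
Gram determinant of its first $k$ groups. The largest value of a selection
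is a positive continuous function of the basis. By compactness it is at
least some $\mu>0$ that depends only on $A$ and $K$.

Now let $Y=\sum_by_be_be_b^*$ with $y_1\ge\cdots\ge y_n>0$, and let $k$ be
the number of eigenvalues that are at least $1$. Take a selection of value
at least $\mu$ for this basis. Let $V$ be the matrix whose columns are its
first $k$ groups, and let $\Delta$ be the diagonal matrix with entry $y_b$
at each vector of group $b$. Each column of $V$ is a different vector
$A_ie_{b'}$, and it occurs in $T_A(Y)$ with weight $y_{b'}\ge y_b$. Hence
$T_A(Y)\succeq V\Delta V^*$, and
\[
 \det(I+cT_A(Y))\ge\det\big(I+c\,\Delta^{1/2}V^*V\Delta^{1/2}\big)
 \ge c^{Kk}\mu\prod_{b\le k}y_b^K .
\]
Since $K-c=1/h$ and $c\ge1/2\ge1/h$, we obtain
\[
 \Phi(Y)\ge\frac1h\sum_{b=1}^n|\log y_b|+\log\big(2^{-Kn}\mu\big).
\]
So the sublevel sets of $\Phi$ are compact subsets of the positive definite
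cone, and $\Phi$ attains its minimum.
\end{proof}

\end{document}
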